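\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\newtheorem{thr}{Theorem}
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{pr}[thr]{Problem}

\theoremstyle{definition}
\newtheorem{ex}[thr]{Example}

\def\size{\operatorname{size}}
\def\Sip{\operatorname{Sip}}
\def\NP{\mathrm{NP}}
\def\BPP{\mathrm{BPP}}

\begin{document}

\title[A hardness theorem for constant-depth circuits]{A hardness theorem for \\ constant-depth circuit minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Boolean function of $n$ variables given by its complete truth table. We study the task of finding the least number of gates in an AND/OR circuit of depth $D$ that computes $f$. Its NP-hardness for $D=2$ has been known since the 1970s, and we treat all larger constant depths. For $D=3$, we prove that the task is NP-hard under randomized polynomial-time reductions, even if an error of any constant factor is allowed. For every fixed $D\geqslant3$, we prove that it is NP-hard under deterministic quasipolynomial-time reductions, even if an error of a factor $n^{\varepsilon}$ is allowed, where $\varepsilon>0$ depends on $D$. This settles the case of circuits, which was left open by Ilango's work on constant-depth formulas.
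\end{abstract}

\maketitle

\section{Introduction}

Let $f:\{0,1\}^n\to\{0,1\}$ be a function given by the list of its $2^n$ values, and let $\theta$ be an integer. The \textit{minimum circuit size problem}, or \textit{MCSP}, asks whether $f$ has a circuit with at most $\theta$ gates. This is the basic task of logic synthesis, and its complexity is tied to circuit lower bounds and cryptography~\cite{KC, MW}, learning~\cite{CIKK}, and average-case complexity~\cite{Hir18}. The task can be posed for any class of circuits. One of the most studied classes is $\mathrm{AC}^0$, which consists of the constant-depth circuits with AND and OR gates of unbounded fan-in.

\begin{pr}\label{prmain}
Is it NP-hard to minimize circuits of a fixed depth $D\geqslant 3$?
\end{pr}

For depth two, the NP-hardness was proved by Masek~\cite{Masek} in the late 1970s, and strong inapproximability results are known~\cite{AHMPS, KS}. Allender, Hellerstein, McCabe, Pitassi, and Saks~\cite{AHMPS} showed that circuits of a sufficiently large constant depth are hard to minimize if Blum integers are hard to factor. Hirahara, Oliveira, and Santhanam~\cite{HOS} obtained NP-hardness for a different model of depth three, with modular counting gates at the bottom. The closest result to ours is due to Ilango~\cite{Ila}, who proved that minimizing \textit{formulas} of any constant depth is NP-hard under randomized quasipolynomial-time reductions. His argument relies on the fact that a formula cannot use a gate twice, and it leaves the case of circuits open. Further hardness results concern functions with many outputs~\cite{ILO}, partial functions~\cite{Hir22}, monotone circuits fitting a list of examples~\cite{CRGS}, and circuits with a random oracle~\cite{Ila23}. As far as we know, Problem~\ref{prmain} has remained open for every $D\geqslant3$, even for randomized quasipolynomial-time reductions.

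\begin{thr}\label{thrintro}
The minimization of depth-three circuits is NP-complete under randomized polynomial-time reductions. For every fixed $D\geqslant3$, the minimization of depth-$D$ circuits is NP-complete under deterministic quasipolynomial-time reductions.
\end{thr}

One step of our proof has an analogue in Shitov's universality theorem for nonnegative matrix factorizations~\cite{Shi}. He encodes a hard problem in a matrix with unknown entries and then attaches a gadget that absorbs whatever values these entries take, at an additive cost known in advance. We do this with truth tables. Our gadget is a small depth-three circuit that recognizes the unknown entries and overrides the output on them. A passage from partial to total functions is also a step in the classical argument for depth two, see~\cite{AHMPS}.

\smallskip

Several ideas are borrowed from earlier work. We use the designs of Nisan and Wigderson~\cite{NW}, which also appear in Hirahara's reduction from a covering problem to the minimization of partial functions~\cite{Hir22}. Taking the conjunction with a random function of new variables is a device of Ilango~\cite{Ila}, although we need a different property of this function (Lemma~\ref{lemrandom}). The last step for depth three is a limit argument in the manner of~\cite{HJP}, and larger depths are handled with H{\aa}stad's lower bound for the Sipser functions~\cite{Has, Sip}.

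\section{The Hardness theorem and its consequences}

A \textit{circuit of depth} $D$ consists of AND and OR gates placed on levels $1,\ldots,D$, one of which is the output gate. The inputs of a gate are literals, constants, or gates of lower levels, and there are no bounds on the fan-in and fan-out. We write $\size_D(f)$ for the least number of gates\footnote{One may also count the literals, or require that wires join consecutive levels and that the types of the levels alternate. This changes the sizes of the circuits constructed below by a factor depending on $D$ only, so the results remain valid.} in such a circuit computing $f$. A \textit{clause} is a disjunction of literals, and a \textit{CNF} is a conjunction of clauses. All logarithms are binary, and \textit{quasipolynomial} time means $2^{(\log N)^{O(1)}}$ on inputs of length $N$.

\medskip

\textbf{The Hardness Theorem for Constant-Depth Circuits.}

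(1) For every integer $C\geqslant1$, there is a randomized polynomial-time algorithm that maps a Boolean formula $\Psi$ to a truth table $f$ and a positive integer $\theta$ with the following properties. If $\Psi$ is satisfiable, then always $\size_3(f)\leqslant\theta$. Otherwise, $\size_3(f)>C\theta$ with probability at least $2/3$.

(2) For every $D\geqslant3$, there are $\varepsilon>0$ and a deterministic quasipolynomial-time algorithm that maps $\Psi$ to the truth table of a function $f$ of $n$ variables and a positive integer $\theta$ with the following properties. If $\Psi$ is satisfiable, then $\size_D(f)\leqslant\theta$. Otherwise, $\size_D(f)>n^\varepsilon\theta$.

\medskip

Every function has a depth-two circuit with at most $2^n+1$ gates, so an optimal circuit can be guessed and checked in time polynomial in $2^n$. Hence our problems belong to NP, and Theorem~\ref{thrintro} follows. The gaps also rule out approximation algorithms, whose running time we measure in terms of the length of the table.

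\begin{cor}
Unless $\NP\subseteq\BPP$, no randomized polynomial-time algorithm approximates $\size_3$ within a constant factor. Unless all problems in $\NP$ can be solved in quasipolynomial time, no quasipolynomial-time algorithm approximates $\size_D$ within the factor $n^\varepsilon$, where $D\geqslant3$ and $\varepsilon=\varepsilon(D)$ is as above.
\end{cor}

\begin{proof}
Such an algorithm, applied to the output of the corresponding reduction, decides satisfiability.
\end{proof}

Let us point out the limits of these results. For $D\geqslant4$, our reduction takes quasipolynomial time, as the one in~\cite{Ila} does, and we do not know how to make it polynomial. We make no claim about minimizing the number of wires, or about circuits of unrestricted depth.

\smallskip

The proof relies on two known theorems. A \textit{hitting set} of a hypergraph $H$ is a set of vertices that meets every edge, and $\tau(H)$ is the least size of such a set. The following is a weak form of the gap reduction of Dinur, Guruswami, Khot, and Regev.

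\begin{thr}[\cite{DGKR}]\label{thrhit}
For every constant $\Gamma>1$, there is $d$ such that it is NP-hard, given a $d$-uniform hypergraph $H$ and a positive integer $t$, to distinguish between the cases $\tau(H)\leqslant t$ and $\tau(H)>\Gamma t$.
\end{thr}

We always assume that $H$ has an edge and that $t$ does not exceed the number of vertices. The \textit{Sipser formula} $\Sip_{D,m}$ is the complete $m$-ary tree with $D$ levels of gates and $m^D$ different variables at the leaves, in which the odd levels consist of OR gates and the even levels consist of AND gates.

\begin{thr}[H{\aa}stad~\cite{Has}]\label{thrhas}
Let $D\geqslant2$ be fixed and $\kappa$ be sufficiently large. Then $\Sip_{D,\kappa^3}$ has no depth-$D$ circuit with at most $2^\kappa$ gates in which every gate of level one has at most $\kappa$ inputs.
\end{thr}

This is a weak form of the bottom fan-in bound from which H{\aa}stad derives his depth hierarchy theorem. He considers an alternating read-once formula of depth $D$ with fan-ins at most $m$, which is a restriction of $\Sip_{D,m}$ up to De Morgan duality. He shows that it has no alternating depth-$D$ circuit with bottom fan-in at most $b$ and at most $2^b$ gates, where $b=\Omega(\sqrt{m/\log m})$. A circuit as in Theorem~\ref{thrhas} is made alternating by merging gates of the same type and inserting gates with one input. The result has $2^{O(\kappa)}$ gates and bottom fan-in at most $\kappa$, and we have $\kappa=o(b)$ for $m=\kappa^3$.

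\smallskip

In Section~\ref{secgadget}, we encode a hypergraph in a function with unknown values and construct the gadget that removes them. Parts (1) and (2) of the Hardness theorem are proved in Sections~\ref{secthree} and~\ref{secall}, respectively.

\section{The proof: A gadget for unknown values}\label{secgadget}

An \textit{incomplete function} is a mapping $\gamma$ from a Boolean cube to $\{0,1,*\}$. Its \textit{completion} is any Boolean function that agrees with $\gamma$ wherever $\gamma\neq*$. If $J$ is the indicator of $\gamma^{-1}(*)$, then $J\vee\varphi$ is one and the same function for all completions $\varphi$. So we can write down its truth table without knowing which completion is the cheapest.

\begin{ex}
Let $\gamma(0,0,0)=0$, $\gamma(1,1,1)=1$, and let the other six values be unknown. Each of $x_1,x_2,x_3$ is a completion, and $J\vee x_i=x_1\vee x_2\vee x_3$ for every $i$. The choice of $i$ can be seen as the choice of a vertex that hits the edge $\{1,2,3\}$.
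\end{ex}

We cannot afford a variable for every vertex of a large hypergraph, so the vertices will be represented by clauses with small overlaps. The following construction of a design is standard.

\begin{lem}\label{lemdesign}
Let $\lambda,\kappa$ be positive integers and $p=6\lambda^2\kappa$. In time $2^{O(p)}$, one can find $2^\kappa$ subsets of $\{1,\ldots,p\}$, each of size $\lambda\kappa$, any two of which have fewer than $\kappa$ common elements.
\end{lem}

\begin{proof}
Consider the words of length $w=\lambda\kappa$ over an alphabet of size $q=6\lambda$. A given word agrees in $\kappa$ or more positions with at most
$$\binom{w}{\kappa}q^{w-\kappa}\leqslant(3\lambda)^\kappa q^{w-\kappa}=2^{-\kappa}q^w$$
words. Hence a greedy search finds $2^\kappa$ words any two of which agree in fewer than $\kappa$ positions. We identify each word with its set of pairs (position, letter), and there are $wq=p$ possible pairs.
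\end{proof}

Let us fix the notation for the rest of the paper. We are given a $d$-uniform hypergraph $H$ with $\tau=\tau(H)$, a positive integer $\lambda$, and a power of two $M$ which is at least the number of vertices and at least the number of edges of $H$. We put
$$R=M^3,\qquad \kappa=7\log M,\qquad p=6\lambda^2\kappa,$$
and we assume
\begin{equation}\label{eqM}
(d+2)p\leqslant M.
\end{equation}
Let $H^*$ be the disjoint union of $R$ copies of $H$, which we call \textit{replicas}. Then $\tau(H^*)=R\tau$, and $H^*$ has at most $M^4$ vertices and at most $M^4$ edges. We assign different sets $S_u$ from Lemma~\ref{lemdesign} to the vertices $u$ of $H^*$, and we think of them as sets of variables among $x=(x_1,\ldots,x_p)$. We denote by $K_u$ the disjunction of the variables in $S_u$. For an edge $e$, we write $T(e)=\bigcup_{u\in e}S_u$.

An \textit{address} is a string $a=(a',a'')$ of further variables, each half having $2\log M$ bits. We fix a mapping $a\mapsto e(a)$ of the $M^4$ addresses onto the edges of $H^*$, and we define
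$$\gamma(a,x)=\begin{cases}
1&\text{if $K_u(x)=1$ for all $u\in e(a)$,}\\
0&\text{if $K_u(x)=0$ for all $u\in e(a)$,}\\
*&\text{otherwise.}
\end{cases}$$
From now on, $J$ is the indicator of the unknown values of this function.

\begin{lem}\label{lemgadget}
(1) The function $\gamma$ has a completion $\varphi$ that is a CNF with $R\tau$ clauses.

\noindent (2) The function $J$ has a circuit with OR gates on level one, AND gates on level two, and an OR gate as the output, with at most $R$ gates on the first two levels.
\end{lem}

\begin{proof}
For (1), take the conjunction of the $K_u$ over a smallest hitting set of $H^*$.

For (2), let $u_1(a),\ldots,u_d(a)$ be the vertices of $e(a)$. We have $J(a,x)=1$ if and only if there are $i\leqslant d$ and $\nu\leqslant p$ such that $x_\nu$ belongs to $T(e(a))$ and equals one, while all variables in $S_{u_i(a)}$ equal zero. For any string $\beta$, the condition $[a''\neq\beta]$ is a clause. We put on level one the $(p+1)M^2$ clauses of the forms
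$$[a''\neq\beta]\qquad\text{and}\qquad[a''\neq\beta]\vee\neg x_\pi.$$
For all $i,\nu$ and every value $\alpha$ of $a'$, we create an AND gate with the following inputs:
\begin{itemize}
\item the variable $x_\nu$ and the literals expressing $a'=\alpha$;
\item the clauses $[a''\neq\beta]$, for all $\beta$ such that $x_\nu\notin T(e(\alpha,\beta))$;
\item the clauses $[a''\neq\beta]\vee\neg x_\pi$, for all $\beta$ and all $x_\pi\in S_{u_i(\alpha,\beta)}$.
\end{itemize}
The disjunction of these $dpM^2$ gates is $J$, and $(dp+p+1)M^2\leqslant R$ by~\eqref{eqM}.
\end{proof}

So the gadget costs no more than the completion. For the lower bounds, we need to read a hitting set off the first level of an arbitrary circuit. Suppose that we have $Q\geqslant 1$ disjoint \textit{blocks} of variables, each a copy of $(a,x)$. We say that an AND or OR of literals \textit{claims} a vertex $u$ in block $j$ if it mentions at least $(d+1)\kappa$ variables of $S_u$ in that block.

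\begin{lem}\label{lemkill}
Let $e_1,\ldots,e_Q$ be edges of $H^*$, and let $\mathcal{G}$ be a family of fewer than $2^\kappa$ gates, each an AND or OR of literals. One can assign values to the $x$-variables outside $T(e_j)$ in every block $j$ so that the following holds. If a gate in $\mathcal{G}$ claims a vertex $u\notin e_j$ in some block $j$, then it becomes constant: one if it is an OR gate, and zero if it is an AND gate.
\end{lem}

\begin{proof}
Choose the values uniformly at random. If $u\notin e_j$, then $|S_u\cap T(e_j)|\leqslant d\kappa$, so a gate claiming $u$ in block $j$ mentions at least $\kappa$ of the assigned variables. It fails to become the required constant with probability at most $2^{-\kappa}$, and the union bound applies.
\end{proof}

\section{The proof: Depth three}\label{secthree}

Let $s$ be a power of two, and let $y=(y',y'')$ consist of two strings of $\log s$ variables. Any function $h(y)$ can be written in the well-known form
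\begin{equation}\label{eqtable}
h(y)=\bigvee_{\alpha}\Big([y'=\alpha]\wedge\bigwedge_{\beta:\,h(\alpha,\beta)=0}[y''\neq\beta]\Big),
\end{equation}
which has $s$ gates on each of the first two levels. We are going to show that a random $h$ keeps the second level of any circuit with $O(s)$ gates so busy that, for some input $y$ with $h(y)=1$, only boundedly many of its gates are left to deal with the other variables.

An \textit{$L$-cover} of a function is its representation as a disjunction of at most $L$ CNFs that use at most $L$ different clauses altogether. If a nonconstant function of $n$ variables has a depth-three circuit with $\sigma$ gates and an OR gate at the output, then it has a $(\sigma+2n)$-cover. To see this, we propagate the constants, merge adjacent gates of the same type, and regard single literals as clauses or CNFs when necessary.

\begin{lem}\label{lemrandom}
Fix a positive integer $c$, and let $s\to\infty$. Let $v$ be a string of $O(\log s)$ variables and $U$ be a set of its values. Then a uniformly random function $h(y)$ has the following property with probability $1-o(1)$.

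Suppose that $g(v,y)\leqslant h(y)$ for all $v\in U$ and all $y$. Then, for any $cs$-cover of $g$, there is $y_0\in h^{-1}(1)$ such that at most $12c^2$ CNFs of the cover accept a point of $U\times\{y_0\}$.
\end{lem}

\begin{proof}
Let $n=O(\log s)$ be the number of variables in $(v,y)$. The \textit{shadow} of a CNF is the set of all $y$ such that it accepts $(v,y)$ for some $v\in U$. There are at most $4^{cns}$ ways to choose a list of $cs$ clauses, and then at most $2^{cns}$ ways to choose $n$ CNFs made of these clauses. Every such choice determines the union $Y$ of the $n$ shadows, and $Y\subseteq h^{-1}(1)$ holds with probability $2^{-|Y|}$. Therefore, with probability at least $1-2^{-cns}$, every such union contained in $h^{-1}(1)$ has at most $4cns$ elements. We assume that this is the case, and also that $|h^{-1}(1)|\geqslant 0.4s^2$, which holds with probability $1-o(1)$.

Now take a $cs$-cover of $g$. All its shadows lie in $h^{-1}(1)$. We pick $n$ of them one after another, with repetitions allowed, each time adding as many new points as possible to the union $Y$. The numbers of added points do not increase, and their sum is at most $4cns$. Hence every shadow of the cover has at most $4cs$ points outside the final set $Y$. For large $s$, the set $h^{-1}(1)\setminus Y$ has at least $s^2/3$ points, so one of them lies in at most
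$$\frac{cs\cdot4cs}{s^2/3}=12c^2$$
shadows.
\end{proof}

Let us prove part (1) of the Hardness theorem. We put $c=10C$ and take an instance $(H,t)$ from Theorem~\ref{thrhit} with $\Gamma=2c$. We apply the construction of Section~\ref{secgadget} with $\lambda=12c^2(d+1)$. Here $M$ is the least power of two that exceeds the numbers of vertices and edges of $H$ and a sufficiently large constant. Since $d$ and $\lambda$ are constants, \eqref{eqM} holds. Let $s$ be the power of two with $Rt\leqslant s<2Rt$, so that $M^3\leqslant s<2M^4$. We choose $h$ uniformly at random and define
$$g(a,x,y)=\begin{cases}
h(y)&\text{if $\gamma(a,x)=1$,}\\
0&\text{if $\gamma(a,x)=0$,}\\
1&\text{if $\gamma(a,x)=*$.}
\end{cases}$$
With one more variable $z$ and a second copy $\tilde y$ of $y$, we put
$$f=\big(z\wedge g(a,x,y)\big)\vee\big(\neg z\wedge\neg h(y)\big)\vee\big(\neg z\wedge\neg h(\tilde y)\big),\qquad\theta=9s.$$
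The last two terms serve to exclude the circuits whose output gate is an AND. The function $f$ has $n=O(\log M)$ variables, so its truth table is computed in polynomial time.

\smallskip

Suppose $\tau\leqslant t$. We have $g=J\vee(\varphi\wedge h)$ with $\varphi$ as in Lemma~\ref{lemgadget}. We take the gadget for $J$ and the representations~\eqref{eqtable} of $h(y)$, $\neg h(y)$, $\neg h(\tilde y)$. We feed the clauses of $\varphi$ into every AND gate in the representation of $h(y)$, feed $z$ or $\neg z$ into each AND gate as appropriate, and join all AND gates by one OR gate. This circuit computes $f$ with at most $R+Rt+6s+1\leqslant9s$ gates, whatever $h$ is.

\smallskip

Now suppose $\tau>2ct$. With probability $1-o(1)$, the function $h$ satisfies Lemma~\ref{lemrandom} both for $v=(a,x)$ with $U=\gamma^{-1}(1)$, and for $v=\tilde y$ with $U$ the whole cube. With probability $1-o(1)$, it is also not a disjunction of at most $12c^2$ CNFs with at most $cs$ clauses each, because there are only $2^{O(s\log s)}$ such functions among all $2^{s^2}$. We fix $h$ with these properties and assume that $f$ has a depth-three circuit with at most $9Cs$ gates. Note that $9Cs+2n\leqslant cs$.

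If the output gate is an AND, we set $z=0$ and negate the circuit by De Morgan's laws. This gives a $cs$-cover of $h(y)\wedge h(\tilde y)$. Substituting the point $y_0$ of Lemma~\ref{lemrandom} for $y$, we express $h(\tilde y)$ as a disjunction of at most $12c^2$ CNFs with at most $cs$ clauses each, which is impossible.

So the output gate is an OR, and setting $z=1$ gives a $cs$-cover of $g$. We substitute the point $y_0$ of Lemma~\ref{lemrandom} and keep only those CNFs that accept a point of $\gamma^{-1}(1)$. We obtain CNFs $\Phi_1,\ldots,\Phi_r$ in $(a,x)$ with $r\leqslant12c^2$. Every point of $\gamma^{-1}(1)$ is accepted by one of them, and every point of $\gamma^{-1}(0)$ is rejected by all of them. They use at most $cs$ clauses altogether, and
$$cs<2cRt<R\tau=\tau(H^*),\qquad cs<M^7=2^\kappa.$$
For every clause that claims a vertex, we mark one such vertex. By the first inequality, some edge $e$ of $H^*$ has no marked vertices. We fix an address $a$ with $e(a)=e$. By Lemma~\ref{lemkill} with $Q=1$, we can fix the $x$-variables outside $T(e)$ so that every clause that claims a vertex is satisfied.

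Setting all variables in $T(e)$ to zero, we get a point where $\gamma=0$. In each $\Phi_i$, we choose a clause that is false at this point. These $r$ clauses claim no vertices, so together they mention fewer than $12c^2(d+1)\kappa=|S_u|$ variables of each $S_u$. Hence, for every $u\in e$, we can find a variable in $S_u$ that none of them mentions, and change its value to one. The new point has $\gamma=1$ and is still rejected by all of $\Phi_1,\ldots,\Phi_r$. This contradiction shows that $\size_3(f)>C\theta$ and proves part (1).

\section{The proof: Arbitrary depth}\label{secall}

Fix $D\geqslant3$. The upper levels of the circuit will now be occupied by a Sipser formula instead of a random function. In the notation of Section~\ref{secgadget}, we put
\begin{equation}\label{eqpar}
\mu=\kappa^3,\quad m=2D\mu,\quad Q=m^{D-1},\quad k=d(d+1)\kappa,\quad\lambda=d+2d(d+1)Q\mu,
\end{equation}
so that $|S_u|=d\kappa+2kQ\mu$. The formula $\Sip_{D,m}$ has $Q$ gates on level one. We replace these gates by new inputs, and we denote the remaining formula by $A$. It is a complete $m$-ary tree of height $D-1$ whose lowest gates are ANDs.

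We take $Q$ blocks of variables, one for each leaf of $A$, and write $\gamma_j$ for $\gamma$ applied to block $j$. If none of the $\gamma_j$ equals $*$, we define
$$f=A(\gamma_1,\ldots,\gamma_Q).$$
Otherwise, we define $f=1$ if the root of $A$ is an OR, and $f=0$ if it is an AND.

\begin{thr}\label{thrall}
If $M$ is sufficiently large in terms of $D$, $Q\leqslant M$, and~\eqref{eqM} holds, then
$$QR\tau/4\leqslant\size_D(f)\leqslant3QR\tau.$$
\end{thr}

\begin{proof}
For the upper bound, we replace every leaf of $A$ by the $R\tau$ clauses of $\varphi$ in the corresponding block, all feeding into the AND gate above that leaf. If the root is an OR, we also feed into it the level-two gates of the gadget for $J$ in every block. If the root is an AND, we do the same with the negations of these gadgets, obtained by De Morgan's laws. Since the root is on level $D\geqslant3$, we get a depth-$D$ circuit for $f$. It has at most $QR\tau+Q+QR\leqslant3QR\tau$ gates.

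For the lower bound, assume that a depth-$D$ circuit computes $f$ with $\sigma<QR\tau/4$ gates. Then $\sigma<M^5$, so $\sigma<2^\kappa$ and $\sigma/R^2<1/2$. We transform this circuit in three steps, keeping all gates on their levels.

\smallskip

\textit{Step 1: choosing the edges.} In every block, we choose one of the $R$ replicas uniformly and independently. We call a level-one gate a \textit{survivor} if it claims at least one vertex, and every vertex that it claims in any block lies in the replica chosen for that block. Any given gate is a survivor with probability at most $1/R$. By Markov's inequality, there are fewer than $Q\tau/2$ survivors with probability greater than $1/2$. A gate that makes claims in two different blocks is a survivor with probability at most $1/R^2$, so such a survivor exists with probability less than $1/2$. Hence we can fix the replicas so that there are fewer than $Q\tau/2$ survivors, and each of them makes claims in a single block.

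We call a block \textit{good} if fewer than $\tau$ survivors make claims in it. More than half of the blocks are good. In a good block $j$, we mark one claimed vertex for each of these survivors, and we take an edge $e_j$ of the chosen replica that has no marked vertices. In any other block, we let $e_j$ be an arbitrary edge of the chosen replica. We set the address in every block $j$ to an address of $e_j$, and we apply Lemma~\ref{lemkill} to the gates of level one.

Consider a level-one gate that claims a vertex in a good block. If it is a survivor, then its marked vertex is outside the chosen edge. If it is not, then it claims, in some block, a vertex outside the chosen replica. In both cases, it has become constant. Therefore, every nonconstant gate of level one now mentions fewer than $k$ variables of $T(e_j)$ in each good block $j$.

\smallskip

\textit{Step 2: pruning the tree.} We call a leaf of $A$ good if its block is good, and we call a gate of $A$ good if it has at least $\mu=m/(2D)$ good children. By induction on $i$, if a node of height $i$ is not good, then the fraction of good leaves below it is at most $i/(2D)$. Since $(D-1)/(2D)<1/2$, the root is good. Hence $A$ contains a complete $\mu$-ary subtree $A'$ of height $D-1$, with the same root, all of whose leaves are good.

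Any $\gamma_j$ can be made equal to a given bit $b$ by setting all variables of $T(e_j)$ to $b$. For every node outside $A'$ whose parent is in $A'$, we do this in all blocks below that node, with $b=0$ if the parent is an OR and $b=1$ if it is an AND. This turns $A$ into $A'$. The only variables left are those of $T(e_j)$, where $j$ runs over the leaves of $A'$.

\smallskip

\textit{Step 3: thinning the blocks.} Let $j$ be a leaf of $A'$. Each set $S_u$ with $u\in e_j$ has at least $|S_u|-d\kappa=2kQ\mu$ variables that belong to no other set of this edge. So we can form $2kQ\mu$ disjoint \textit{columns} in block $j$, each consisting of one such variable for every $u\in e_j$. We select $\mu$ of these columns uniformly at random, independently for different $j$. A nonconstant level-one gate meets at most $kQ$ columns in all blocks together. The probability that $\kappa$ or more of them are selected is at most
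$$(kQ)^\kappa\left(\frac{\mu}{2kQ\mu}\right)^\kappa=2^{-\kappa}.$$
As $\sigma<2^\kappa$, we can fix a selection for which every such gate meets fewer than $\kappa$ selected columns.

For each selected column, we substitute one new variable for all of its variables, and we set all the remaining variables to zero. For a leaf $j$ of $A'$, all clauses $K_u$ with $u\in e_j$ turn into the disjunction of the same $\mu$ new variables. So $\gamma_j$ never takes the value $*$ and equals this disjunction. The resulting circuit computes $\Sip_{D,\mu}$ with fewer than $2^\kappa$ gates, and each level-one gate is a constant or can be written with fewer than $\kappa$ inputs. This contradicts Theorem~\ref{thrhas}.
\end{proof}

To finish the proof of part (2), we enlarge the gap in Theorem~\ref{thrhit} by a standard substitution. Let $(H_1,t_1)$ be an instance for $\Gamma=2$, where $H_1$ is $d_1$-uniform and has $N$ vertices. By adding isolated vertices, we may assume that $N$ is large. Given $H_{i-1}$, we construct $H_i$ by taking a separate copy of $H_{i-1}$ for every vertex of $H_1$. An edge of $H_i$ is obtained by choosing an edge $e$ of $H_1$, choosing one edge in the copy corresponding to each vertex of $e$, and taking the union of the latter edges.

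A set of vertices is a hitting set of $H_i$ if and only if the copies in which it meets every edge correspond to a hitting set of $H_1$. Therefore $\tau(H_i)=\tau(H_1)^i$. The hypergraph $H_i$ is $d_1^i$-uniform and has $N^i$ vertices.

We take $i=\lceil\log\log N\rceil$, $H=H_i$, $d=d_1^i$, $t=t_1^i$, and we let $M$ be the least power of two that is at least $N^{id}$. Then $d$, $\log M$, $p$, and all parameters in~\eqref{eqpar} are $(\log N)^{O(1)}$, so Theorem~\ref{thrall} applies. The function $f$ has
$$n=Q(p+4\log M)=(\log N)^{O(1)}$$
variables, and its truth table is computed deterministically in quasipolynomial time. We put $\theta=3QRt$. If $\tau(H_1)\leqslant t_1$, then $\size_D(f)\leqslant\theta$. If $\tau(H_1)>2t_1$, then $\tau>2^it\geqslant t\log N$, and
$$\size_D(f)>\frac{\log N}{12}\,\theta\geqslant n^\varepsilon\theta$$
for a suitable $\varepsilon>0$ depending only on $D$. This completes the proof of the Hardness theorem.

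\end{document}
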